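\documentclass{amsproc}
\usepackage{amssymb,amsmath}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}

\begin{document}
\title[Speedups of scenery extensions]{Speedups of scenery extensions and
quantitative orbit equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi$ grow faster than the logarithm. At every entropy there is a
continuum of ergodic transformations, none of which is obtained from another
by a speedup or an orbit equivalence with $\varphi$-integrable exponent. For
an explicit family we determine exactly which pairs are $L^p$ orbit
equivalent. For $0<p<1$ these relations are distinct and not transitive, and
the equivalence relations they generate are not Borel reducible to
isomorphism. The $T,T^{-1}$ transformation is $\log^q$-integrably orbit
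equivalent to a Bernoulli shift when $q<2$, and is not when $q>2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be an invertible measure preserving transformation of a Lebesgue
probability space $(X,\mu)$. Suppose that $\mu(E)>0$, that $k:E\to\Z$ is
measurable, and that $Tx=S^{k(x)}x$ is a bijection of $E$. Then $T$ preserves
the measure on $E$, and we call $T=S^k$ an \emph{orbit change} of $S$ with
\emph{exponent} $k$. If $E=X$ and $k\ge1$, then $T$ is a \emph{speedup} of
$S$. If $E=X$ and $T$ has the same orbits as $S$, so that also $S=T^l$, then
every transformation isomorphic to $T$ is \emph{orbit equivalent} to $S$.

Let $\varphi:[0,\infty)\to[0,\infty)$ be nondecreasing. An orbit equivalence
is \emph{$\varphi$-integrable} if $\varphi(|k|)$ and $\varphi(|l|)$ are
integrable. We write
\[
T_0\prec_\varphi S
\]
if $T_0$ is a factor of some orbit change $S^k$ (with normalized measure) for
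which $\int_E\varphi(|k|)\,d\mu<\infty$. This is a weak requirement. It is met
by speedups with $\varphi$-integrable exponent, and by orbit equivalences in
which only $k$ is controlled. The labels $L^p$ and $\log^q$ refer to
$\varphi(t)=t^p$ and $\varphi(t)=(\log(1+t))^q$.

Unrestricted exponents distinguish nothing. All aperiodic ergodic
transformations are orbit equivalent \cite{D}, and each is isomorphic to a
speedup of any other \cite{AOW}. Babichev and Fieldsteel \cite{BF} proved the
corresponding speedup theorem for compact group extensions, and with Burton
\cite{BBF} for locally compact groups. At the other extreme, $L^1$ orbit
equivalence is isomorphism up to inversion \cite{Be}. The study of what lies
between goes back to Rudolph's restricted orbit equivalence \cite{R}; the
formulation by integrability conditions is from \cite{DKLT}. A theorem of Kerr
and Li \cite{KL} implies that $\log$-integrable orbit equivalence preserves
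entropy, and this fails slightly below the logarithm \cite{C2}. The other
known results for sublinear $\varphi$ produce equivalences. Belinskaya's
theorem fails \cite{CJLT}, loose Bernoullicity is not preserved when $p<1/2$
\cite{C2}, and any two odometers \cite{NP}, indeed any two rank one
transformations \cite{CP}, are $\varphi$-integrably orbit equivalent. To our
knowledge no invariant other than entropy has been found for any sublinear
$\varphi$, and transitivity has been open (see \cite{C1}, \cite{CP}).

We show that entropy ceases to be the only obstruction as soon as $\varphi$
passes the logarithm. If $\varphi(t)/\log t\to\infty$, then at every entropy
there is a continuum of ergodic transformations that are pairwise
incomparable under $\prec_\varphi$ (Theorem \ref{antichain}). For powers the
obstruction is exact. We exhibit transformations $T_\gamma$, $0<\gamma<1$, of
any common entropy, such that for $\gamma<\gamma'$ the transformations
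$T_\gamma$ and $T_{\gamma'}$ are $L^p$ orbit equivalent if and only if
\[
p<\min\Big\{\frac{\gamma}{\gamma'},\frac{1-\gamma'}{1-\gamma}\Big\}
\]
(Theorem \ref{exponent}). So $L^p$ orbit equivalence is not transitive for any
$p\in(0,1)$. The equivalence relation it generates is not Borel reducible to
the orbit relation of any Polish group action, in contrast with the case $p=1$
(Theorem \ref{complexity}). Finally, Kalikow \cite{Ka} proved that the
$T,T^{-1}$ transformation is not loosely Bernoulli. We find how far its orbits
must be rearranged to make it Bernoulli: this can be done with
$\log^q$-integrable exponents if $q<2$, and cannot if $q>2$ (Theorem
\ref{kalikow}). We do not decide the case $q=2$ of that theorem, or the case
$\varphi=\log$ of Theorem \ref{antichain}.

All our examples are walks in a random scenery, and the obstruction comes from
a speedup. Suppose the walk has a speedup that moves the walker exactly one
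site to the right. If its exponent has finite entropy, then a long stretch of
scenery can be read, up to a small fraction of its entropy, from any slightly
corrupted name: we follow the speedup and pay to correct each error we meet.
This property survives an orbit change with moderate exponents. On the other
hand, the walk visits each site many times, so the scenery can be recorded
along the orbit at a small cost in entropy per unit time. If the names of $S$
are built from independent symbols that are not repeated too often, then a
slight corruption erases any such record. These two facts are incompatible
unless $S$ has as much scenery as the walk, and repeats it as often.

Reading a scenery from a corrupted name is also the theme of \cite{Ka}, and of
the work of Austin \cite{A} and Lakrec \cite{La}, where it is done by
multiscale combinatorics. The use of a speedup replaces that analysis by the
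chain rule for entropy. In particular, we never need the order of the points
along an orbit to be respected.

\section{Preliminaries}

Logarithms and entropies are taken to base $2$, and $\N=\{1,2,\dots\}$.

\subsection{Orbit changes}

For a function $g$ on the domain of a transformation $T$, define $g^{(t)}$,
$t\in\Z$, by $g^{(0)}=0$ and $g^{(t+1)}=g^{(t)}+g\circ T^t$. If $T=S^k$, then
$T^\tau=S^{k^{(\tau)}}$ for every integer valued function $\tau$. A union
bound gives
\begin{equation}\label{union}
\mu\Big\{x\in E:\max_{|t|\le N}|k^{(t)}(x)|>Nu\Big\}\le 2N\,\mu\{|k|>u\}.
\end{equation}

\begin{lemma}\label{elementary}
\begin{enumerate}
\item[(a)] If $T_0\prec_\varphi S$ and $S$ is a factor of $S'$, then
$T_0\prec_\varphi S'$.
\item[(b)] If $T_0\prec_{\log^q}S$ and $S$ is induced by $S'$, then
$T_0\prec_{\log^q}S'$.
\item[(c)] Transformations joined by a finite chain of $L^p$ orbit
equivalences are $L^{p'}$ orbit equivalent for some $p'>0$.
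\item[(d)] If $k\in L^p$ with $0<p<1$, then
$\int_E\max_{|t|\le N}|k^{(t)}|^p\,d\mu=o(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), lift the exponent. For (b), let $r$ be the return time and put
$r^*=\sup_{t\ne0}|r^{(t)}/t|$, the sums being along $S$. The maximal
inequality gives $\mu\{r^*>u\}=O(1/u)$, so $\log r^*$ has all moments. The new
exponent is at most $|k|r^*$ in absolute value.

For (c), suppose $T=S^k$ and $T'=T^l$ with $k,l\in L^p$, $p\le1$. By
\eqref{union},
\[
\mu\{|k^{(l)}|>N^{1+2/p}\}\le\mu\{|l|>N\}+O(1/N)=O(N^{-p}).
\]
So $k^{(l)}$ has a moment of positive order, and we iterate.

For (d), the integrand is at most
$(2Nu)^p+\sum_{-N\le t<N}(|k|^p\mathbf 1_{|k|>u})\circ T^t$. Integrate, divide
by $N$, and let first $N$ and then $u$ tend to infinity.
\end{proof}

\subsection{Entropy and resampling}

We write $H$ for the entropy of a random variable and $I$ for mutual
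information. An integer valued $b$ has finite entropy if $\log(1+|b|)$ is
integrable. If $W$ takes at most $M$ values, and $V$ agrees with a function of
$V'$ off a set of measure $\eta$, then conditioning on that set shows that
\begin{equation}\label{fano}
H(W\mid V')\le H(W\mid V)+1+\eta\log M.
\end{equation}
For arbitrary $V,V'$ we have $I(W;V)\le I(V;V')+H(W\mid V')$, that is,
\begin{equation}\label{common}
H(W)\le H(W\mid V)+H(W\mid V')+I(V;V').
\end{equation}
The next lemma is a form of Marton's transportation inequality \cite{M}.

\begin{lemma}\label{resampling}
(Resampling Lemma) Let $\xi=(\xi_1,\dots,\xi_n)$ have independent, countably
valued coordinates, let $y$ be a finite valued random variable on the same
space, and let $0\le l\le n$. Then $(\xi,y)$ can be coupled with a vector
$\xi'$ so that $\xi_i'=\xi_i$ for $i\le l$ and
\[
I(\xi';y)\le H(\xi_1,\dots,\xi_l),\qquad
\sum_i\mathbb P(\xi_i\ne\xi_i')^2\le H(y).
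\]
\end{lemma}

\begin{proof}
Generate $y,\xi_1,\dots,\xi_l$, and then the pairs $(\xi_i,\xi'_i)$ for
$i>l$ in order. Given all earlier choices, use an optimal coupling of the law
of $\xi_i$ given $(y,\xi_1,\dots,\xi_{i-1})$ with the unconditional law of
$\xi_i$. Then $(\xi'_i)_{i>l}$ is independent of $(y,\xi_1,\dots,\xi_l)$,
which gives the first inequality. By the inequalities of Pinsker and Jensen,
and independence,
\[
\mathbb P(\xi_i\ne\xi'_i)^2\le I(\xi_i;y,\xi_1,\dots,\xi_{i-1})
=I(\xi_i;y\mid\xi_1,\dots,\xi_{i-1}).
\]
The sum of the right sides is $I(\xi;y)\le H(y)$.
\end{proof}

\subsection{Scenery extensions}

Let $\sigma$ be the left shift on $\{0,1\}^\Z$ with the fair coin measure.

\begin{definition}
Let $R$ be an aperiodic transformation of $(\Omega,\nu)$ and let
$c:\Omega\to\Z$ be measurable. The associated \emph{scenery extension} is
\[
R_c(\omega,s)=(R\omega,\sigma^{c(\omega)}s).
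\]
A \emph{translation by $a$} is a speedup $R^\tau$ of $R$ such that
$c^{(\tau)}=a$ almost everywhere.
\end{definition}

Thus a translation is a speedup, in the sense of \cite{BF} and \cite{BBF}, of
the $\Z$-extension defined by $c$, whose skewing function is constant.

Our main examples are as follows. Let $R$ be the dyadic odometer on
$\{0,1\}^\N$. The letters $A$ and $B$ will always denote infinite subsets of
$\N$ with infinite complement. Put
\[
d_A(n)=|A\cap[1,n]|,\qquad e_A(n)=n-d_A(n).
\]
For $\omega,\omega'$ differing in finitely many digits, put
\[
\Delta_A(\omega,\omega')=\sum_{n\in A}(\omega'_n-\omega_n)2^{d_A(n)-1}.
\]
Let $T_A=R_c$, where $c(\omega)=\Delta_A(\omega,R\omega)$. So the digits in
$A$ give the position of the walker in binary, and the other digits count
repetitions. These are versions of the adic transformations that Zatitskiy
\cite{Z} used to realize scaling entropy sequences. For $h\in[0,\infty]$ let
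$T_{A,h}$ be the product of $T_A$ with a Bernoulli shift of entropy $h$ on a
countable alphabet (trivial if $h=0$).

If $n(\omega)$ is the least $n\in A$ with $\omega_n=0$, then
\begin{equation}\label{tau}
\tau_A(\omega)=1+\sum_{i\notin A,\ i<n(\omega)}2^{i-1}
\end{equation}
defines a translation by $1$. Indeed, $R^{\tau_A}$ acts as the odometer on the
digits in $A$ and fixes the other digits.

An \emph{$n$-block} of $T_{A,h}$ is an orbit segment of length $2^n$ along
which the digits beyond the $n$th are constant. During an $n$-block the walker
visits an interval of $2^{d_A(n)}$ sites, each $2^{e_A(n)}$ times. The
\emph{data} of the block are the $2^{d_A(n)}$ scenery bits at these sites,
followed by the $2^n$ Bernoulli letters read along the block. These entries
are independent of one another and of the position of a point in its block.
Let $\mathcal F_n$ be the $\sigma$-algebra generated by this position and the
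data. The $\mathcal F_n$ increase to the full $\sigma$-algebra, since almost
surely the digits in $A$ include infinitely many zeros and ones.

\begin{lemma}
$T_{A,h}$ is ergodic and has entropy $h$.
\end{lemma}

\begin{proof}
It suffices to treat $h=0$. The product of the odometer with $\sigma$ is
ergodic, so a function invariant under $T_A^{\tau_A}$ depends only on
$\omega$. If it is $T_A$-invariant, it is therefore constant. For $n\ge r$ the
finite partition $\mathcal F_r$ has at most $2^{2^{d_A(n)}}$ names along
$n$-blocks, and $2^{d_A(n)}=o(2^n)$. So the entropy is zero.
\end{proof}

\section{Basic comparison procedure}

All our negative results come from the Comparison Lemma of this section. We
prepare for it with one lemma on reading information from a corrupted name,
and one on erasing it.

Suppose that a scenery extension $R_c$ is a factor of an orbit change $T=S^k$
with domain $E\subset X$. We regard $\omega$, $s$ and $c$ as functions on $E$.
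Define
\[
W_a=(s_0,\dots,s_{a-1})\ \text{ on }E,\qquad W_a=*\ \text{ off }E.
\]
Then $W_a$ takes at most $2^{a+1}$ values, and
\begin{equation}\label{lower}
H(W_a)\ge\mu(E)\,a.
\end{equation}
If $R^\tau$ is a translation by $a$, then $T^\tau$ is a bijection of $E$ that
replaces $s$ by $\sigma^as$. Extended by the identity, it is a measure
preserving bijection $S^b$ of $X$, where $b=k^{(\tau)}$ on $E$ and $b=0$ off
$E$. We call $b$ the \emph{$S$-exponent} of the translation. The map $S^b$
lifts to every extension of $S$, and we keep the same notation for lifted
objects.

\begin{definition}
Let $P$ be a finite valued function on $X$. An \emph{$\varepsilon$-copy} of
$P$ is a function $Z$ on some extension of $(X,\mu,S)$, with values in the
range of $P$, that differs from $P$ on a set of measure less than
$\varepsilon$. We write
\[
Z\langle m\rangle=(Z\circ S^i)_{|i|\le2^m}.
\]
A sequence of pairs of nonnegative integers $(a_j,m_j)$ with $a_j\to\infty$ is
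\emph{recoverable} if for every $\delta>0$ there are $P$ and $\varepsilon>0$
such that, for all large $j$ and all $\varepsilon$-copies $Z$ of $P$,
\[
H(W_{a_j}\mid Z\langle m_j\rangle)\le\delta a_j.
\]
\end{definition}

By Fano's inequality, $H(P\mid Z)$ is small, uniformly in $Z$, when
$\varepsilon$ is small.

\begin{lemma}\label{recovery}
(Recovery Lemma)
\begin{enumerate}
\item[(a)] Suppose some translation by $1$ has an $S$-exponent $b$ of finite
entropy. Write $U=S^b$ and $U^i=S^{b(i)}$, where $b(i)=\sum_{l<i}b\circ U^l$.
If $a_j\to\infty$ and
\[
\mu\Big\{\max_{0\le i<a_j}|b(i)|>2^{m_j}\Big\}\to0,
\]
then $(a_j,m_j)$ is recoverable.
\item[(b)] Suppose that for each $j$ there is a translation by $2^j$ with
$S$-exponent $b_j$, and that $u_j$ is a nondecreasing sequence in $\N$ with
\[
\sum_j\big(2^{-j}u_j+\mu\{|b_j|>2^{u_j}\}\big)<\infty.
\]
Then $(2^j,u_j+j)$ is recoverable.
\end{enumerate}
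\end{lemma}

\begin{proof}
(a) The function $V=(W_1,b)$ has finite entropy. So we can choose a finite
valued $P$, and then $\varepsilon$, so that $H(V\mid Z)<\delta/2$ for all
$\varepsilon$-copies $Z$ of $P$. Write $(a,m)=(a_j,m_j)$. Let $G_i$ be the
event that $|b(l)|\le2^m$ for $0\le l\le i$. Let $V_i=V\circ U^i$ on $G_i$,
and let $V_i$ be a new symbol off $G_i$.

The variables $V_0,\dots,V_{i-1}$ determine whether $G_i$ occurs. If it does,
they determine $b(i)$, and so they tell us which coordinate of
$Z\langle m\rangle$ is $Z\circ U^i$. Since $U$ preserves measure,
\[
H(V_i\mid V_0,\dots,V_{i-1},Z\langle m\rangle)
\le H(V\circ U^i\mid Z\circ U^i,\mathbf 1_{G_i})\le H(V\mid Z).
\]
Hence $H(V_0,\dots,V_{a-1}\mid Z\langle m\rangle)\le\delta a/2$. These
variables determine $W_a$ on $G_{a-1}$, whose measure tends to $1$. By
\eqref{fano}, $H(W_a\mid V_0,\dots,V_{a-1})=o(a)$, and (a) follows.

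(b) Put $m_j=u_j+j$, $p_j=\mu\{|b_j|>2^{u_j}\}$ and
$h_j=H(W_{2^j}\mid Z\langle m_j\rangle)$. The word $W_{2^{j+1}}$ is determined
by $W_{2^j}$ and $W_{2^j}\circ S^{b_j}$. Let $b_j'$ equal $b_j$ where
$|b_j|\le2^{u_j}$, and $0$ elsewhere. Then $H(b'_j)\le u_j+2$. Since
$2^{m_{j+1}}\ge2^{m_j}+2^{u_j}$, the pair $(Z\langle m_{j+1}\rangle,b'_j)$
determines $Z\langle m_j\rangle\circ S^{b_j}$ off a set of measure $p_j$. By
\eqref{fano} and invariance of the measure,
\[
h_{j+1}\le2h_j+u_j+3+p_j(2^j+1).
\]
So the increments of $2^{-j}h_j$ are bounded above by the terms of a
convergent series that does not depend on $Z$. Choose $j_0$ so that its tail
from $j_0$ is less than $\delta/2$. Take $P=W_{2^{j_0}}$, and take
$\varepsilon$ so small that $H(P\mid Z)<\delta/2$. Then $2^{-j}h_j<\delta$ for
all $j\ge j_0$.
\end{proof}

In the rest of this section $S=T_{B,h}$.

\begin{lemma}\label{erasure}
(Erasure Lemma) For every finite valued $P$ and $\varepsilon>0$ there are
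$\eta>0$ and $r\in\N$ with the following property. If $m\ge r$ and $Y$ is a
finite valued function with $H(Y)\le\eta$, then there is an $\varepsilon$-copy
$Z$ of $P$ such that
\[
I(y;z)\le2^{d_B(m)},
\]
where $y$ and $z$ are the $Y$-name and the $Z$-name of the $m$-block
containing a random point. If $2^{e_B(m)}H(Y)\le\eta$, then $Z$ can be chosen
so that $I(y;z)=0$.
\end{lemma}

\begin{proof}
Choose $r$ and an $\mathcal F_r$-measurable $P'$, with values in the range of
$P$, such that $\mu\{P\ne P'\}<\varepsilon/2$. Choose $\eta$ with
$2^{r+1}\sqrt\eta<\varepsilon/2$. Let $\theta$ be the position of a point in
its $m$-block, and let $\xi$ be the data of that block. Every function that is
constant on $m$-blocks is independent of $\theta$. Therefore
\[
H(y)\le\sum_{i<2^m}H(Y\mid\theta=i)\le2^mH(Y).
\]
Apply Lemma \ref{resampling} to $(\xi,y)$, with $l=2^{d_B(m)}$ for the first
assertion and $l=0$ for the second. Form an extension of $S$ by attaching to
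each $m$-block of an orbit, independently, a vector $\xi'$ drawn from its
conditional law given the pair $(\xi,y)$ of that block. Now $P'$ is a function
of $(\theta,\xi)$. Let $Z$ be the same function of $(\theta,\xi')$. Then $z$
is a function of $\xi'$, and the bounds on $I(y;z)$ follow.

To compute $P'$ we use only the data of one $r$-block, which comprise at most
$2^r$ scenery bits and $2^r$ letters. As $\theta$ varies, all scenery bits of
the $m$-block are used equally often, and so are all letters. Thus
$\mathbb P(Z\ne P')\le2^r(\bar p_1+\bar p_2)$, where $\bar p_1$ and $\bar p_2$
are the averages of $\mathbb P(\xi_i\ne\xi'_i)$ over the scenery bits and over
the letters. By the Cauchy--Schwarz inequality,
$\bar p_2^{\,2}\le2^{-m}H(y)\le\eta$. In the first case $\bar p_1=0$. In the
second,
\[
\bar p_1^{\,2}\le2^{-d_B(m)}H(y)\le2^{e_B(m)}H(Y)\le\eta.
\]
So $Z$ is an $\varepsilon$-copy of $P$.
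\end{proof}

\begin{lemma}\label{comparison}
(Comparison Lemma) Let $R_c$ be a factor of an orbit change $T=S^k$ of
$S=T_{B,h}$. Suppose that $(a_j,m_j)$ is recoverable, that $m_j/a_j\to0$, and
that $N_j$ are integers with $N_j/a_j\to\infty$ and
\begin{equation}\label{local}
\mu\big\{x\in E:\ |c^{(t)}|>a_j\text{ or }|k^{(t)}|>2^{m_j}
\text{ for some }|t|\le N_j\big\}\to0.
\end{equation}
Then
\[
a_j=O\big(2^{d_B(m_j)}\big)\qquad\text{and}\qquad
N_j/a_j=O\big(2^{e_B(m_j)}\big).
\]
\end{lemma}

\begin{proof}
Suppose not, and pass to a subsequence along which one of the two ratios tends
to infinity. We drop the index from $a_j$ and $N_j$. Fix
$0<\delta<\mu(E)/3$, take $P$ and $\varepsilon$ from the definition of
recoverability, and fix $L\in\N$ with $2^{1-L}<\delta$. Put $m=m_j+L$.

Step 1. We record the scenery cheaply. Since $T$ is aperiodic, it has a
Rokhlin tower of height $N$ that covers $E$ up to measure $o(1)$. Let
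$Y=(s_i)_{-a\le i<2a}$ on the base of the tower, and $Y=*$ elsewhere on $X$.
The points $T^tx$ are distinct, so \eqref{local} forces $N\le2^{m_j}$ for
large $j$. Hence $m\to\infty$, $\log N=o(a)$, and eventually
\[
H(Y)\le\frac{3a+\log(4N)}{N}\le\frac{4a}{N}.
\]

Step 2. We erase the record. We have $H(Y)\to0$. Replacing $m_j$ by $m$ changes
$d_B$ and $e_B$ by at most $L$, so either $2^{d_B(m)}=o(a)$ or
$2^{e_B(m)}H(Y)\to0$. For large $j$, Lemma \ref{erasure} therefore gives an
$\varepsilon$-copy $Z$ of $P$ with $I(y;z)=o(a)$. The position $\theta$ in the
$m$-block is independent of $(y,z)$, so
\[
I\big((y,\theta);(z,\theta)\big)=m+I(y;z)=o(a).
\]

Step 3. We read $W_a$ from $z$. Off a set of measure less than $\delta$, all
the points $S^ix$ with $|i|\le2^{m_j}$ lie in the $m$-block of $x$. There
$(z,\theta)$ determines $Z\langle m_j\rangle$. By recoverability and
\eqref{fano},
\[
H(W_a\mid z,\theta)\le2\delta a+o(a).
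\]

Step 4. We read $W_a$ from $y$. For $x\in E$ outside a set of measure $o(1)$
there is a $t\in[0,N)$ such that $T^{-t}x$ is in the base of the tower, and
such that $i=k^{(-t)}(x)$ and $v=c^{(-t)}(x)$ satisfy $|i|\le2^{m_j}$ and
$|v|\le a$. Then $W_a(x)$ is the subword of $Y(S^ix)$ beginning at index $-v$.
Specifying $i$, $v$ and whether $x\in E$ takes $m_j+O(\log a)=o(a)$ bits, and
$Y(S^ix)$ is an entry of $y$ off the exceptional set of Step 3. So
\[
H(W_a\mid y,\theta)\le\delta a+o(a).
\]

By \eqref{common}, Steps 2--4 give $H(W_a)\le3\delta a+o(a)$. This contradicts
\eqref{lower}.
\end{proof}

For the examples $T_A$ the lemma takes the following form. We say that $A$ has
\emph{bounded gaps} if, for some $g$, it meets every interval of $g$ positive
integers.

\begin{lemma}\label{dyadic}
Let $A$ have bounded gaps, and let $T_A$ be a factor of an orbit change
$T=S^k$ of $S=T_{B,h}$. Suppose that $f=\log(1+|k|)$ is integrable and that
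\begin{equation}\label{sum}
\sum_{n\notin A}2^{e_A(n)}\int_{\{f>n^2\}}f\,d\mu<\infty.
\end{equation}
Let $m(n)\in\N$ satisfy $m(n)=o(2^{d_A(n)})$ and
\begin{equation}\label{range}
\mu\Big\{x\in E:\max_{|t|\le2^n}|k^{(t)}|>2^{m(n)}\Big\}\to0.
\end{equation}
Then $d_A(n)-d_B(m(n))$ and $e_A(n)-e_B(m(n))$ are bounded above.
\end{lemma}

\begin{proof}
We first show that the $S$-exponent $b$ of the translation \eqref{tau} has
finite entropy. For $n\notin A$, let $C_n$ be the set of points of $E$ whose
digits in $A\cap[1,n]$ all equal $1$. If $\tau_A>1$ and $n$ is the largest
index in the sum \eqref{tau}, then the point lies in $C_n$ and
$\tau_A\le2^n$. So on $E$,
\[
\log(1+|b|)\le f+\sum_{n\notin A}\mathbf 1_{C_n}
\Big(n+n^2+\sum_{0\le t<2^n}(f\mathbf 1_{f>n^2})\circ T^t\Big).
\]
We have $\mu(C_n)\le2^{-d_A(n)}$, which decays exponentially. Also, any $2^n$
consecutive points of a $T$-orbit include exactly $2^{e_A(n)}$ points of
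$C_n$. Thus the integral of the inner sum over $C_n$ is the $n$th term of
\eqref{sum}, and $\log(1+|b|)$ is integrable.

Suppose that one of the two differences, call it $D_n$, tends to infinity
along a subsequence. Let $g$ bound the gaps of $A$. Along the subsequence let
$L=L_n\to\infty$, and put
\[
a=2^{d_A(n)-L},\qquad N=2^{n-(g+1)L},\qquad\text{so that}\quad
N/a=2^{e_A(n)-gL}.
\]
We let $L$ grow so slowly that $m(n)/a\to0$, $N/a\to\infty$ and
$D_n-gL\to\infty$.

Off a set of measure at most $2^{-L}$, the first $a$ iterates of the
translation change no digit beyond the $n$th, and so move the point by fewer
than $2^n$ steps of $T$. By \eqref{range} and Lemma \ref{recovery}(a), the
sequence $(a,m(n))$ is recoverable. Off a set of measure at most $2^{1-L}$,
the maps $T^t$ with $|t|\le N$ change no digit beyond $n-gL$, and then
$|c^{(t)}|\le2^{d_A(n-gL)}\le a$. So \eqref{local} holds. Lemma
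\ref{comparison} now says that $D_n-gL$ is bounded above, a contradiction.
\end{proof}

\section{Inequivalence theorem}

\begin{theorem}\label{antichain}
Suppose that $\varphi(t)/\log t\to\infty$, and let $h\in[0,\infty]$. There is
a family of continuum many ergodic transformations of entropy $h$ such that
$T\not\prec_\varphi S$ for any two distinct members $T$ and $S$. In
particular, no two members are $\varphi$-integrably orbit equivalent, and none
is isomorphic to a speedup of another with $\varphi$-integrable exponent.
Moreover, $T\not\prec_\varphi S$ whenever $T$ is a member and $S$ is a
Bernoulli shift or the dyadic odometer.
\end{theorem}

\begin{proof}
Put
\[
\psi_n=\min\Big\{n,\ \inf\Big\{\frac{\varphi(t)}{\log(1+t)}:
\log(1+t)>n^2\Big\}\Big\}.
\]
This sequence is nondecreasing and tends to infinity. Choose $n_1<n_2<\cdots$
with $\psi_{n_j}\ge4^j$ and $n_{j+1}>2^{n_j}$. For an infinite set
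$\mathcal I\subset\N$, let $A(\mathcal I)$ be the complement of
\[
\{n_j:\ 3^i\le j<3^{i+1}\text{ for some }i\in\mathcal I\}.
\]
We claim that if $\mathcal I\setminus\mathcal J$ is infinite, then
$T_{A(\mathcal I)}\not\prec_\varphi T_{A(\mathcal J),h'}$ for every $h'$.

Write $A=A(\mathcal I)$ and $B=A(\mathcal J)$. Suppose that $k$ is an exponent
contradicting the claim, and let $f=\log(1+|k|)$. Then $f$ is integrable, and
\begin{equation}\label{psi}
\psi_n\int_{\{f>n^2\}}f\,d\mu\le\int_{\{f>n^2\}}\varphi(|k|)\,d\mu\to0.
\end{equation}
The set $A$ has bounded gaps, and $e_A(n_j)\le j$. Hence \eqref{sum} holds,
the term with index $n_j$ being $O(2^{-j})$.

Let $m(n)=n+\lceil2^n/\psi_n\rceil$ for large $n$. Then eventually
$m(n)-n\ge n^2$ and $m(n)\le2^n$. By \eqref{psi} and Markov's inequality,
$2^n\mu\{f>m(n)-n\}\to0$, so \eqref{union} gives \eqref{range}. Finally
$2^{e_A(n)}\le\psi_n^{1/2}$ for $n\ge n_1$, so
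$m(n)2^{-d_A(n)}=O(\psi_n^{-1/2})\to0$.

By Lemma \ref{dyadic}, $e_A(n)-e_B(m(n))$ is bounded above. But take a large
$i\in\mathcal I\setminus\mathcal J$, and let $n=n_j$ with $j=3^{i+1}-1$. Then
$e_A(n)\ge2\cdot3^i$. Since $m(n)<n_{j+1}$ and $i\notin\mathcal J$, we have
$e_B(m(n))<3^i$. This contradiction proves the claim.

Now let $\mathcal I$ range over a continuum of infinite sets with pairwise
finite intersections, and take the transformations $T_{A(\mathcal I),h}$. Each
has $T_{A(\mathcal I)}$ as a factor, so the claim applies. The last assertion
follows from Lemma \ref{elementary}(a), because the odometer and every
Bernoulli shift are factors of some $T_{A(\mathcal J),h'}$.
\end{proof}

\section{Exponent theorem}

Fix $h\in[0,\infty]$. For $0<\gamma<1$, let $T_\gamma=T_{A,h}$, where $A$ is
defined by $d_A(n)=\lfloor\gamma n\rfloor$. Put
\[
p(\gamma,\gamma')=\min\Big\{\frac{\gamma'}{\gamma},
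\frac{1-\gamma'}{1-\gamma}\Big\}.
\]

\begin{theorem}\label{exponent}
Let $\gamma\ne\gamma'$ and $p>0$. Then $T_\gamma\prec_{L^p}T_{\gamma'}$ if and
only if $p<p(\gamma,\gamma')$. The two transformations are $L^p$ orbit
equivalent if and only if $p<\min\{p(\gamma,\gamma'),p(\gamma',\gamma)\}$.
Consequently, on the ergodic transformations of entropy $h$, the relations of
$L^p$ orbit equivalence for $0<p<1$ are pairwise distinct, and none is
transitive.
\end{theorem}

In view of this, let $\sim_p$ be the equivalence relation generated by $L^p$
orbit equivalence. We give the group of measure preserving transformations its
weak topology.

\begin{theorem}\label{complexity}
There is a continuous map $u\mapsto S_u$ from $\prod_{i\ge1}\{0,\dots,i\}$ to
the ergodic transformations of entropy $h$ such that, for every $p\in(0,1)$,
\[
S_u\sim_pS_v\iff\sup_i|u_i-v_i|<\infty.
\]
Hence every $K_\sigma$ equivalence relation is Borel reducible to $\sim_p$,
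and $\sim_p$ is not Borel reducible to the orbit relation of any Borel action
of a Polish group. In particular it is not Borel reducible to isomorphism.
\end{theorem}

Both theorems follow from the next lemma. The equivalence in part (a) merely
rearranges digits, as do the orbit equivalences between odometers of different
ranks in \cite{DKLT}.

\begin{lemma}\label{powers}
\begin{enumerate}
\item[(a)] Let $\pi$ be the permutation of $\N$ that maps $A$ onto $B$ and is
increasing on $A$ and on its complement. There is an orbit equivalence that
realizes $T_{A,h}$ as $T_{B,h}^k$, where $k\in L^p$ whenever
$p\limsup\pi(n)/n<1$. The other exponent is in $L^p$ whenever
$p\limsup\pi^{-1}(n)/n<1$.
\item[(b)] Suppose that $A$ has bounded gaps, $0<p<1$, and
$T_A\prec_{L^p}T_{B,h}$. Then there are $m(n)\in\N$ with
$n/p-m(n)\to\infty$ such that $d_A(n)-d_B(m(n))$ and $e_A(n)-e_B(m(n))$ are
bounded above.
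\end{enumerate}
\end{lemma}

\begin{proof}
(a) Move the digit $\omega_n$ to position $\pi(n)$, and keep $s$. This map
preserves measure and carries $\Delta_A$ to $\Delta_B$, so it carries orbits
of $T_A$ onto orbits of $T_B$. If $h>0$, leave each Bernoulli letter attached
to its point of the orbit. The reordering depends only on $\omega$, so the
letters read in the new order have the same law, independently of
$(\omega,s)$. With probability $2^{-n}$ the odometer changes exactly the first
$n$ digits, and then $\log|k|\le\max_{i\le n}\pi(i)$. The assertion about $k$
follows, and the other is symmetric.

(b) By Lemma \ref{elementary}(d) and Markov's inequality, \eqref{range} holds
if $n/p-m(n)$ tends to infinity slowly enough. Then
$m(n)=O(n)=o(2^{d_A(n)})$. Condition \eqref{sum} holds because
$\mu\{f>u\}=O(2^{-pu})$. Apply Lemma \ref{dyadic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exponent}]
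Let $A$ and $B$ correspond to $\gamma$ and $\gamma'$. Then $\pi(n)/n$ tends to
$\gamma/\gamma'$ along $A$, and to $(1-\gamma)/(1-\gamma')$ along its
complement. So Lemma \ref{powers}(a) gives both positive assertions.

For the negative assertions it is enough to exclude
$T_\gamma\prec_{L^p}T_{\gamma'}$ when $p=p(\gamma,\gamma')$, a number less
than $1$. Take $m(n)$ from Lemma \ref{powers}(b). If $p=\gamma'/\gamma$, then
\[
d_A(n)-d_B(m(n))=\gamma'\big(n/p-m(n)\big)+O(1)\to\infty.
\]
If $p=(1-\gamma')/(1-\gamma)$, then in the same way
$e_A(n)-e_B(m(n))\to\infty$. Either case contradicts the lemma.

For $\gamma<1/2$ the pair $T_\gamma,T_{1-\gamma}$ has critical exponent
$\gamma/(1-\gamma)$, which takes every value in $(0,1)$. So the relations are
distinct. Given $p<1$, choose $\gamma$ with $\gamma/(1-\gamma)=p$. Consecutive
points of a fine enough subdivision of $[\gamma,1-\gamma]$ give $L^p$ orbit
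equivalent transformations, while the endpoints do not.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complexity}]
Let $\mathcal L$ be the convex set of functions $x:\N\to[0,\infty)$ with
$|x(j+1)-x(j)|\le1$. For $x\in\mathcal L$, put
$n_j(x)=\lfloor4^j2^{x(j)}\rfloor$ and let $A_x$ be the complement of
$\{n_j(x):j\in\N\}$. We have $2n_j(x)\le n_{j+1}(x)\le16n_j(x)$, so $A_x$ has
bounded gaps and density one. We claim that $T_{A_x,h}\sim_pT_{A_{x'},h}$ if
and only if $x-x'$ is bounded.

If $\sup|x-x'|\le\delta$, both upper limits in Lemma \ref{powers}(a) are at
most $2^\delta$. So the two transformations are $L^p$ orbit equivalent when
$p2^\delta<1$. If $x-x'$ is merely bounded, subdivide the segment from $x$ to
$x'$. Conversely, $\sim_p$ implies $L^{p'}$ orbit equivalence for some
$p'\in(0,1)$, by Lemma \ref{elementary}(c). Lemma \ref{powers}(b), at
$n=n_j(x)$, then gives an integer $C\ge0$ with $n_{j-C}(x')\le n_j(x)/p'$ for
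large $j$. Hence $n_j(x')\le16^Cn_j(x)/p'$, and $x'-x$ is bounded above.
Symmetry proves the claim.

Given $u$, define $x_u\in\mathcal L$ by concatenating, for $i=1,2,\dots$, the
finite sequences $(\min\{u_i,l,2i-l\})_{0\le l<2i}$. Then
$\sup|x_u-x_v|=\sup|u_i-v_i|$, and we put $S_u=T_{A_{x_u},h}$. If $A$ and $B$
agree on $[1,n]$, then $T_{A,h}=T_{B,h}$ off a set of measure $2^{-n}$. This
gives continuity.

The relation of bounded difference on $\prod_i\{0,\dots,i\}$ is universal
among $K_\sigma$ equivalence relations \cite{Ro}. One of these, eventual
equality of sequences in the Cantor set, is not Borel reducible to the orbit
relation of any Borel action of a Polish group \cite{KeL}. The remaining
assertions follow.
\end{proof}

\section{Bernoulli theorem}

In this section $R$ is the shift on $\{-1,1\}^\Z$ with the fair coin measure
$\nu$, and $c(\omega)=\omega_0$. Then $K=R_c$ is the $T,T^{-1}$
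transformation. Recall that every loosely Bernoulli transformation is
isomorphic to one induced by a Bernoulli shift or by the dyadic odometer
\cite{ORW}.

\begin{theorem}\label{kalikow}
\begin{enumerate}
\item[(a)] If $q>2$ and $S$ is loosely Bernoulli, of any entropy, then
$K\not\prec_{\log^q}S$.
\item[(b)] There is an orbit equivalence between $K$ and the Bernoulli shift
$R$ that is $\log^q$-integrable for every $q<2$.
\end{enumerate}
\end{theorem}

For (a) we need translations. They come from the familiar balancing of local
times; see \cite{MR} for this construction and sharper tail estimates.

\begin{lemma}\label{matching}
For every $a\in\N$ there is a translation $R^{\tau_a}$ by $a$ such that
$\nu\{\tau_a>t\}\le C(a^2/t)^{1/6}$ for all $t\ge a^2$, where $C$ is absolute.
\end{lemma}

\begin{proof}
Let $\tau_a$ be the least $n\ge1$ such that the walk $(c^{(i)})_{0\le i\le n}$
has visited $0$ and $a$ equally often. Divide the walk into cycles, each going
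from $0$ to $a$ and back to $0$. In one cycle the numbers of visits to $0$
(not counting the final return) and to $a$ are independent and have the same
law. So their differences, over successive cycles, are independent,
identically distributed and symmetric. If $\tau_a$ exceeds the duration of $J$
cycles, then the first $J$ partial sums of these differences are positive. By
the theorem of Sparre Andersen \cite[Ch.~XII]{Fe}, this has probability at most
$\binom{2J}{J}4^{-J}\le J^{-1/2}$. The duration of $J$ cycles has the law of
the hitting time of $2Ja$, which exceeds $t$ with probability
$O(Ja/\sqrt t)$. Take $J=\lceil(t/a^2)^{1/3}\rceil$.

Clearly $c^{(\tau_a)}=a$. For each site $v$, read the visits of the two-sided
walk to $v$ as left parentheses and its visits to $v+a$ as right parentheses.
Then $i\mapsto i+\tau_a(R^i\omega)$ takes each left parenthesis to its mate.
We have shown that almost surely every left parenthesis has a mate, and by
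time reversal so does every right one. Hence $R^{\tau_a}$ is a bijection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kalikow}(a)]
Suppose not. By Lemma \ref{elementary}(a) and (b), we may assume that $K$ is a
factor of an orbit change $S^k$ of $S=T_{B,h}$, where $k$ is
$\log^q$-integrable and $B=\{2,4,8,\dots\}$. Choose $\eta\in(0,1)$ with
$q(1-\eta)\ge2+2\eta$. For $a=a_j=2^j$, put
\[
t_j=\lceil a^{2+\eta}\rceil,\qquad u_j=\lceil a^{1-\eta}\rceil+3j,\qquad
m_j=u_j+j.
\]
By \eqref{union} and Markov's inequality,
\begin{equation}\label{kalrange}
\mu\Big\{\max_{|t|\le t_j}|k^{(t)}|>2^{u_j}\Big\}
=O\big(t_j\,a^{-q(1-\eta)}\big)=O(a^{-\eta}).
\end{equation}
Together with Lemma \ref{matching}, this shows that the $S$-exponent $b_j$ of
the translation by $a$ satisfies $\mu\{|b_j|>2^{u_j}\}=O(a^{-\eta/6})$. So
$(a_j,m_j)$ is recoverable, by Lemma \ref{recovery}(b). With
$N_j=\lceil a^{3/2}\rceil$, condition \eqref{local} follows from
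\eqref{kalrange} and Kolmogorov's inequality. Lemma \ref{comparison} gives
$a_j=O(2^{d_B(m_j)})=O(m_j)$. But $m_j=o(a_j)$.
\end{proof}

For (b) we sort pieces of the orbit according to the scenery they see, so that
the scenery can be inferred from the new position of a piece. The pieces are
delimited by nested markers, as in the codes of Keane and Smorodinsky
\cite{KS}. Reordering sub-blocks at successive scales is also the basis of the
constructions in \cite{C2}.

\begin{proof}[Proof of Theorem \ref{kalikow}(b)]
Define $r_0=0$, $\kappa_1=1$ and
\[
l_n=2^{\kappa_n+1},\qquad r_n=\lceil\kappa_nl_n^{1/2}\rceil,\qquad
\kappa_{n+1}=20r_n.
\]
Call $(\omega,s)$ an \emph{$n$-marker} if $\omega_0=-1$ and
$\omega_{-1}=\dots=\omega_{-\kappa_n}=1$. The $n$-markers have measure $1/l_n$
and include the $(n+1)$-markers. In this proof an \emph{$n$-block} is a
$K$-orbit segment that starts just after one $n$-marker and ends at the next.
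Its steps form an \emph{$n$-word}, that is, a word in which
$1^{\kappa_n}(-1)$ occurs at the end and nowhere else. Conditional on starting
an $n$-block, the word $w$ has probability $2^{-|w|}$ and is independent of
the scenery. The length $L_n$ of the $n$-block containing a random point
satisfies, for $i\in\N$,
\begin{equation}\label{length}
\nu\{L_n\le i\}\le i/l_n,\qquad
\nu\{L_n>2(\kappa_n+1)i\}\le2\exp(-i/l_n).
\end{equation}
For the second bound, look for markers in $i$ disjoint windows on each side.

Step 1. We rearrange the blocks. For each $n$-word $w$ and each scenery $s$,
seen from the start of the block, we define a permutation of the positions of
$w$. The rearranged word is denoted $F_n^s(w)$. For $n=1$ use the identity.

An $(n+1)$-word is a concatenation $w_1\cdots w_J$ of $n$-words, of which only
the last ends in $1^{\kappa_{n+1}}(-1)$. Let $v_i$ be the sum of the steps
preceding $w_i$. The \emph{type} of the $i$th block is
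$(s_{v_i+t})_{|t|\le r_n}$, and we number the types from $1$ to
$\Theta=2^{2r_n+1}$. Put two indices less than $J$ in the same \emph{class} if
their words have the same length and the same sum. First rearrange each $w_i$
into $F_n^{\sigma^{v_i}s}(w_i)$. Then, among the slots occupied by each class,
sort the blocks of that class by type, keeping ties in their original order.
The last block stays last. This defines $F_{n+1}^s$.

We check by induction that $F_n^s$ is a bijection of the set of $n$-words that
preserves length and sum. It only permutes the constituent $1$-words and keeps
the last in place, so it maps $n$-words to $n$-words. In passing from $n$ to
$n+1$, the sequence of lengths and sums of the constituent $n$-words is
unchanged. That sequence and $s$ determine the sorting, so the input can be
recovered from the output. An injection of the finite set of $(n+1)$-words of
a given length is a bijection. Induction also shows that the permutation of an
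$n$-word $w$ depends on $s$ only at sites within $r_{n-1}$ of the range of the
walk $w$.

We have now put a new order on every $n$-block. These orders are consistent,
and each block is an interval in the larger ones. Almost surely any two points
of an orbit share a block. The points that are first, or last, in all their
blocks form a null set. So the successor map $S$ of the new order is a
measure preserving transformation with the same orbits as $K$.

Step 2. We estimate the exponents. If $x$ is not a $1$-marker, then $Sx=Kx$.
If $x$ is an $n$-marker but not an $(n+1)$-marker, then $Sx$ and $Kx$ lie in
the $(n+1)$-block of $x$, so both exponents are at most $L_{n+1}(x)$ in
absolute value. Split according to whether $L_{n+1}\le l_{n+1}^2$. By
\eqref{length}, the integral of $\log^q(1+L_{n+1})$ over the $n$-markers is
\[
O(\kappa_{n+1}^q/l_n)=O\big(\kappa_n^q\,l_n^{q/2-1}\big).
\]
This is summable for $q<2$.

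Step 3. The process $(c\circ S^i)$ has law $\nu$. Indeed, the $c$-name of an
$n$-block is $w$ in the order of $K$, and $F_n^s(w)$ in the order of $S$. By
Step 1 these have the same law. So the probabilities of any word of length $t$
in the two processes differ by $O(t/l_n)$, the contribution of the ends of
blocks. Let $n\to\infty$.

It remains to show that the $\sigma$-algebra $\mathcal G$ generated by this
process is the full $\sigma$-algebra. Rearranged $n$-words are $n$-words, so
the process reveals the division of the $S$-orbit into $n$-blocks. It
therefore reveals the rearranged words, the classes and the slots.

Step 4. We predict types. If a class has $M$ slots, predict that the block in
its $i$th slot has type $\lceil i\Theta/M\rceil$. This prediction is
$\mathcal G$-measurable. We claim that it is correct for the $n$-block of a
random point, with probability tending to $1$.

Let $M_\vartheta$ be the number of blocks in the class with type at most
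$\vartheta$. Since the class is sorted, the number of wrong predictions in it
is at most
\[
\sum_{\vartheta=1}^{\Theta}
\big|M_\vartheta-\lfloor\vartheta M/\Theta\rfloor\big|.
\]
Condition on the original $(n+1)$-word, and let $\Lambda$ be the largest number
of visits its walk makes to one site. Each type is uniformly distributed, and
two types are independent if $|v_i-v_{i'}|>2r_n$. So $M_\vartheta$ has mean
$\vartheta M/\Theta$ and variance at most $M(4r_n+1)\Lambda$. The expected
number of errors in the class is therefore at most
$5\Theta(r_n\Lambda L_{n+1})^{1/2}$. The blocks of length at most $l_n^2$ fall
into at most $3l_n^4$ classes. Hence the expected fraction of the
$(n+1)$-block covered by wrongly predicted blocks of such lengths is at most
\begin{equation}\label{errors}
15\,l_n^6\,\Theta\,(r_n\Lambda/L_{n+1})^{1/2}.
\end{equation}
By \eqref{length}, $l_{n+1}^{0.9}\le L_{n+1}\le l_{n+1}^{1.1}$ with
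probability tending to $1$. The maximal local time of simple random walk
during $[-t,t]$ is almost surely $O(\sqrt{t\log\log t})$ \cite{Kes}, so also
$\Lambda\le l_{n+1}^{0.6}$ with probability tending to $1$. On these events,
which depend only on the $(n+1)$-word,
\[
(\Lambda/L_{n+1})^{1/2}\le l_{n+1}^{-0.15}\le2^{-3r_n},
\]
and \eqref{errors} is at most $30\,l_n^6r_n^{1/2}2^{-r_n}$, which tends to $0$.
Finally, the $n$-blocks that are longer than $l_n^2$, or are last in their
$(n+1)$-block, cover measure at most
$\nu\{L_n>l_n^2\}+l_n^2/l_{n+1}$, which also tends to $0$. This proves the
claim.

Step 5. We recover the point. By \eqref{length}, $L_n/(\kappa_nl_n)$ is
bounded in probability. So the range of the walk in the $n$-block of $x$ has
diameter $o(r_n)$ in probability. Also $r_{n-1}=o(r_n)$. Thus, with probability
tending to $1$, the type is correctly predicted and the walk $w$ of the block
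stays within $r_n-r_{n-1}$ of its start.

Let $\tilde s$ be the predicted type, extended by zeros. On the event just
described, $\tilde s$ and the true scenery give the same permutation of $w$.
So applying $(F_n^{\tilde s})^{-1}$ to the rearranged word yields $w$. We then
know the permutation, and hence the original position of $x$ in its block. This
gives the coordinates $\omega_i$ of $x$ throughout the block, and the
coordinates $s_i$ for $|i|\le r_{n-1}$. Each fixed coordinate of $x$ thus
agrees with a $\mathcal G$-measurable function off a set of arbitrarily small
measure. So $c$ generates for $S$, and by Step 3, $S$ is isomorphic to $R$.
\end{proof}

\begin{thebibliography}{DKLT}

\bibitem[A]{A} T. Austin, Scenery entropy as an invariant of RWRS processes,
arXiv:1405.1468.

\bibitem[AOW]{AOW} P. Arnoux, D. S. Ornstein, B. Weiss, Cutting and stacking,
interval exchanges and geometric models, \textit{Israel J. Math.} \textbf{50}
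(1985), 160--168.

\bibitem[BBF]{BBF} A. Babichev, R. M. Burton, A. Fieldsteel, Speedups of
ergodic group extensions, \textit{Ergodic Theory Dynam. Systems} \textbf{33}
(2013), 969--982.

\bibitem[BF]{BF} A. Babichev, A. Fieldsteel, Speedups of compact group
extensions, arXiv:1112.4377.

\bibitem[Be]{Be} R. M. Belinskaya, Partitions of Lebesgue space in
trajectories defined by ergodic automorphisms, \textit{Funct. Anal. Appl.}
\textbf{2} (1968), 190--199.

\bibitem[CJLT]{CJLT} A. Carderi, M. Joseph, F. Le Ma\^{\i}tre, R. Tessera,
Belinskaya's theorem is optimal, arXiv:2201.06662.

\bibitem[C1]{C1} C. Correia, Rank-one systems, flexible classes and Shannon
orbit equivalence, arXiv:2407.06997.

\bibitem[C2]{C2} C. Correia, Odomutants and flexibility results for
quantitative orbit equivalence, arXiv:2504.02021.

\bibitem[CP]{CP} C. Correia, S. Petrakos, Quantitative orbit equivalence for
rank-one systems, arXiv:2609.24820.

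\bibitem[DKLT]{DKLT} T. Delabie, J. Koivisto, F. Le Ma\^{\i}tre, R. Tessera,
Quantitative measure equivalence between amenable groups, \textit{Ann. H.
Lebesgue} \textbf{5} (2022), 1417--1487.

\bibitem[D]{D} H. A. Dye, On groups of measure preserving transformations I,
\textit{Amer. J. Math.} \textbf{81} (1959), 119--159.

\bibitem[Fe]{Fe} W. Feller, \textit{An Introduction to Probability Theory and
Its Applications}, vol.~II, 2nd ed., Wiley, 1971.

\bibitem[Ka]{Ka} S. Kalikow, $T,T^{-1}$ transformation is not loosely
Bernoulli, \textit{Ann. of Math.} \textbf{115} (1982), 393--409.

\bibitem[KS]{KS} M. Keane, M. Smorodinsky, A class of finitary codes,
\textit{Israel J. Math.} \textbf{26} (1977), 352--371.

\bibitem[KeL]{KeL} A. S. Kechris, A. Louveau, The classification of
hypersmooth Borel equivalence relations, \textit{J. Amer. Math. Soc.}
\textbf{10} (1997), 215--242.

\bibitem[KL]{KL} D. Kerr, H. Li, Entropy, virtual Abelianness, and Shannon
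orbit equivalence, arXiv:2202.10795.

\bibitem[Kes]{Kes} H. Kesten, An iterated logarithm law for local time,
\textit{Duke Math. J.} \textbf{32} (1965), 447--456.

\bibitem[La]{La} T. Lakrec, Scenery reconstruction for random walk on random
scenery systems, arXiv:1909.07470.

\bibitem[M]{M} K. Marton, A simple proof of the blowing-up lemma,
\textit{IEEE Trans. Inform. Theory} \textbf{32} (1986), 445--446.

\bibitem[MR]{MR} P. M\"orters, I. Redl, Skorokhod embeddings for two-sided
Markov chains, \textit{Probab. Theory Related Fields} \textbf{165} (2016),
483--508.

\bibitem[NP]{NP} P. Naryshkin, S. Petrakos, Quantitative orbit equivalence for
$\Z$-odometers, arXiv:2510.16749.

\bibitem[ORW]{ORW} D. S. Ornstein, D. J. Rudolph, B. Weiss, Equivalence of
measure preserving transformations, \textit{Mem. Amer. Math. Soc.} no.~262
(1982).

\bibitem[Ro]{Ro} C. Rosendal, Cofinal families of Borel equivalence relations
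and quasiorders, \textit{J. Symbolic Logic} \textbf{70} (2005), 1325--1340.

\bibitem[R]{R} D. J. Rudolph, Restricted orbit equivalence, \textit{Mem. Amer.
Math. Soc.} no.~323 (1985).

\bibitem[Z]{Z} P. B. Zatitskiy, On the possible growth rate of a scaling
entropy sequence, \textit{J. Math. Sci.} \textbf{215} (2016), 715--733.

\end{thebibliography}
\end{document}
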